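\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,left=2.7cm,right=2.7cm,top=2.5cm,bottom=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Om}{\Omega}
\newcommand{\dd}{\,d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Mcont}{\mathcal M_c^+}

\title[Sums of weighted Neumann and Steklov eigenvalues]{Sharp bounds for sums of weighted Neumann and Steklov eigenvalues in high dimensions}
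\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P15; Secondary 35P20, 49R05}
\keywords{Weighted Neumann eigenvalues, Steklov eigenvalues, Kr\"oger's inequality, Riesz means}

\begin{document}
\begin{abstract}
In every sufficiently large dimension $n$, we show that Kr\"oger's inequality survives, with the same constant, when Lebesgue measure is replaced by an arbitrary nonatomic measure. For every bounded open set $\Om\subset\R^n$, every finite nonatomic measure $\mu$ on $\overline\Om$ and every $k\ge1$, the mass-normalized eigenvalues satisfy
\begin{equation*}
\sum_{j=0}^{k-1}\overline\lambda_j^N(\Om,\mu)\le\frac{n}{n+2}\,\frac{4\pi^2}{\omega_n^{2/n}}\,|\Om|^{(n-2)/n}\,k^{1+2/n},
\end{equation*}
where $\omega_n$ is the volume of the unit ball. The constant is optimal on every Lipschitz domain. We obtain a remainder of optimal order and prove that asymptotically extremal measures equidistribute. As a consequence, we find the sharp constant in the summed form of the Colbois--El Soufi--Girouard inequality for Steklov eigenvalues. Both inequalities are false in the plane.
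\end{abstract}
\maketitle

\section{Introduction}

Sharp upper bounds for Neumann eigenvalues begin with Szeg\H{o} \cite{Sze} and Weinberger \cite{Wei}, who showed that the ball maximizes the first positive one at fixed volume. For the whole spectrum, P\'olya conjectured that the leading term of Weyl's law is an upper bound, and he studied the case of tiling domains \cite{Pol}; see \cite{FLPS,HJLW} for recent progress. Kr\"oger \cite{Kro} proved the conjecture on average. His bound for the sum of the first $k$ Neumann eigenvalues holds on all domains and has the constant dictated by Weyl's law. Further developments can be found in \cite{Lap,EHIS,FL}.

The Steklov problem
\begin{equation*}
\begin{cases}
\ \Delta u=0&\text{in }\Om,\\
\ \partial_\nu u=\sigma u&\text{on }\partial\Om
\end{cases}
\end{equation*}
has eigenvalues $0=\sigma_0(\Om)<\sigma_1(\Om)\le\cdots$ on a bounded Lipschitz domain. Colbois, El Soufi, and Girouard \cite{CEG} proved that
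\begin{equation}\label{eq:CEG}
\sigma_k(\Om)|\partial\Om|\,|\Om|^{(2-n)/n}\le C_nk^{2/n}.
\end{equation}
Their argument uses the method of Korevaar \cite{Kor} and Grigor'yan, Netrusov, and Yau \cite{GNY}, which applies to the eigenvalues of any nonatomic measure. It rests on metric decompositions and does not identify the optimal constants. Girouard, Karpukhin, and Lagac\'e \cite{GKL} showed that weighted Neumann spectra are limits of normalized Steklov spectra. Sharp Steklov bounds of the form \eqref{eq:CEG} are therefore bounds for arbitrary weights.

In the plane the optimal right-hand side of \eqref{eq:CEG} is $8\pi k$ \cite{KNPP,GKL}. In higher dimensions, Vinokurov \cite{Vin} found the optimal bounds for $k=1,2$ when $n\ge7$. Chen, Liu, and Yang \cite{CLY} settled the case $k=1$ for $3\le n\le6$. These proofs test the Rayleigh quotient with one explicit harmonic map into a sphere, and the maximizing densities are far from constant. The results leave open what happens further up the spectrum:
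\begin{quote}
\textbf{Question.} \emph{For large $k$, can an uneven distribution of mass beat Lebesgue measure? In particular, does Kr\"oger's inequality hold with Weyl's constant for every measure, and hence for Steklov eigenvalues?}
\end{quote}
We prove that Kr\"oger's inequality does hold for every nonatomic measure in all sufficiently high dimensions, and that it fails for $n=2$.

\subsection{Variational framework and normalization}
Let $\Om\subset\R^n$ be a nonempty bounded open set and put $\mathscr D(\Om)=H^1(\Om)\cap C^0(\overline\Om)$. We write $\Mcont(\overline\Om)$ for the finite nonnegative nonatomic Radon measures on $\overline\Om$. Following \cite{Kok,GKL,Vin}, for $0\ne\mu\in\Mcont(\overline\Om)$ and $j\ge0$ set
\begin{equation}\label{eq:minmax}
\lambda_j^N(\Om,\mu)=\inf_F\ \max_{v\in F\setminus\{0\}}\frac{\int_\Om|\nabla v|^2\dd x}{\int_{\overline\Om}v^2\dd\mu}.
\end{equation}
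The infimum runs over the $(j+1)$-dimensional subspaces of $\mathscr D(\Om)$ that inject into $L^2(\mu)$. Define
\begin{equation*}
\overline\lambda_j^N(\Om,\mu)=\mu(\overline\Om)\lambda_j^N(\Om,\mu),\qquad
\ell_j=\ell_j(\Om,\mu)=|\Om|^{(2-n)/n}\,\overline\lambda_j^N(\Om,\mu).
\end{equation*}
The numbers $\ell_j$ are finite. They are unchanged by dilations and by multiplying $\mu$ by a positive constant. On a Lipschitz domain,
\begin{equation}\label{eq:steklov}
\ell_j\bigl(\Om,\mathcal H^{n-1}|_{\partial\Om}\bigr)=\sigma_j(\Om)|\partial\Om|\,|\Om|^{(2-n)/n},
\end{equation}
while Weyl's law for the Neumann Laplacian reads
\begin{equation}\label{eq:weyl}
\ell_j(\Om,dx)\sim W_nj^{2/n},\qquad W_n=4\pi^2\omega_n^{-2/n}.
\end{equation}

\subsection{Main results}
No regularity of $\Om$ or $\mu$ is needed for the inequalities.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, for each $n\ge n_0$, the following holds with some $c_n>0$. For every nonempty bounded open set $\Om\subset\R^n$ and every nonzero $\mu\in\Mcont(\overline\Om)$,
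\begin{align}
\sum_{j\ge0}(z-\ell_j)_+&\ge\frac{2}{n+2}W_n^{-n/2}z^{1+n/2}\bigl(1+c_n\min\{1,z^{-1/2}\}\bigr)&&(z>0),\label{eq:riesz}\\
\sum_{j=0}^{k-1}\ell_j&\le\frac{n}{n+2}W_nk^{1+2/n}-c_nk^{1+1/n}&&(k\ge1).\label{eq:sum}
\end{align}
The leading constants are optimal on every Lipschitz domain, and the remainder in \eqref{eq:sum} has optimal order.

If $\Om$ is fixed and $\mu_k\in\Mcont(\overline\Om)$ are probability measures with
\begin{equation}\label{eq:extremal}
k^{-1-2/n}\sum_{j=0}^{k-1}\ell_j(\Om,\mu_k)\longrightarrow\frac{n}{n+2}W_n,
\end{equation}
then $\mu_k$ converges weakly to $|\Om|^{-1}\mathbf 1_\Om\dd x$.
\end{theorem}

\begin{remark}
For $\mu=dx$, the leading term of \eqref{eq:sum} is Kr\"oger's inequality. Integrating \eqref{eq:riesz} gives the sharp bounds for all Riesz means of order greater than one, and also $\sum_je^{-t\ell_j}\ge(4\pi t)^{-n/2}$. For $z=\ell_k$ the left-hand side of \eqref{eq:riesz} is at most $kz$, so
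\begin{equation}\label{eq:individual}
\ell_k\le\Bigl(\frac{n+2}{2}\Bigr)^{2/n}W_nk^{2/n}\qquad(k\ge1).
\end{equation}
\end{remark}

\begin{remark}\label{rem:plane}
A restriction on the dimension is necessary. For $n=2$ let $\Om=\{1<|x|<e^{\pi k}\}$ and $\mu=|x|^{-2}dx$. This is the Neumann problem on the flat cylinder $(0,\pi k)\times\mathbb S^1$. Its mass is $2\pi^2k$, and its first $k$ eigenvalues are $(j/k)^2$ with $0\le j<k$. Hence
\begin{equation*}
\sum_{j=0}^{k-1}\ell_j=\frac{\pi^2}{3}(k-1)(2k-1)\sim\frac{\pi}{3}\cdot\frac12W_2k^2,
\end{equation*}
which exceeds Kr\"oger's bound for large $k$.
\end{remark}

The choice of the boundary measure gives the Steklov inequality.

\begin{corollary}\label{cor:steklov}
For $n\ge n_0$, every bounded Lipschitz domain $\Om\subset\R^n$ satisfies
\begin{equation}\label{eq:steklov-sum}
|\partial\Om|\,|\Om|^{(2-n)/n}\sum_{j=0}^{k-1}\sigma_j(\Om)\le\frac{n}{n+2}W_nk^{1+2/n}-c_nk^{1+1/n}\qquad(k\ge1).
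\end{equation}
The supremum of the left-hand side over all such domains is at least $\frac{n}{n+2}W_nk^{1+2/n}-C_nk^{1+1/n}$. For $n=2$, inequality \eqref{eq:steklov-sum} fails even with $c_n=0$.
\end{corollary}

\begin{remark}
The constant $n_0$ is effective but large, and we have not tried to optimize it. We do not treat the dimensions $3\le n<n_0$. Nor do we prove the termwise inequality $\ell_k\le W_nk^{2/n}$, which would contain P\'olya's conjecture.
\end{remark}

As in \cite{Vin,CLY}, we test with sphere-valued maps, but here the target is infinite-dimensional and the map is built from $\mu$. Kr\"oger's plane waves cease to be orthogonal when the density varies. In one variable, orthogonality is restored by using the mass as a coordinate. This device appears in Hersch, Payne, and Schiffer \cite{HPS} and in the orbitals of March and Young \cite{MY}. We use an operator-valued version of it along a random direction, in the spirit of the dimension lifting of Laptev \cite{Lap} and Laptev and Weidl \cite{LW}. The resulting loss is quadratic in the deviation of $\mu$ from Lebesgue measure. In high dimensions, a slight change of amplitude gains more than this. Strongly concentrated mass is split off by partial balayage \cite{GS} and handled by a second, cruder map.

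Section~\ref{sec:maps} constructs the two maps and estimates their energy. Section~\ref{sec:comparison} combines them to prove the inequality for bounded densities. Section~\ref{sec:proof} passes to general measures and completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:steklov}.

\section{The comparison maps}\label{sec:maps}
From now on $n\ge4$, and $C$ denotes constants that do not depend on $n$. Hilbert spaces are complex and separable, inner products are linear in the second variable, and the Fourier transform is unitary. A \emph{density} is a bounded, nonnegative, compactly supported measurable function on $\R^n$. We work at the spectral parameter $n$ and put
\begin{equation*}
N=(2\pi)^{-n}\omega_nn^{n/2}.
\end{equation*}

\begin{definition*}[Adapted map]
A Lipschitz map $P$ from $\R^n$ to the unit sphere of a Hilbert space $\cH$ is \emph{adapted} to a density $m$ if
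\begin{equation*}
N\int|\langle P(x),v\rangle|^2m(x)\dd x\le\|v\|^2\qquad(v\in\cH).
\end{equation*}
\end{definition*}

For $m\le1$, the plane waves with frequencies $|\xi|<\sqrt n$ give an adapted map with $|\nabla P|^2=n^2/(n+2)$. We need a substitute for general $m$.

\subsection{The map along one direction}
Fix $\zeta\in\mathbb S^{n-1}$ and write $x=y\zeta+x'$, with $x'\in\zeta^\perp\cong\R^{n-1}$. Let
\begin{equation*}
\kappa(\xi)=(n-|\xi|^2)_+^{1/2}\quad(\xi\in\R^{n-1}),\qquad Z=(2\pi)^{1-n}\int\kappa^3\dd\xi.
\end{equation*}
The letter $\kappa$ also denotes the corresponding Fourier multiplier on $\cH_0=L^2(\R^{n-1})$. Each squared coordinate has mean $n/(n+2)$ on the ball of radius $\sqrt n$ in $\R^n$. Slicing this ball gives
\begin{equation}\label{eq:moments}
\int\frac{\kappa\dd\xi}{(2\pi)^{n-1}}=\pi N,\qquad
\int\frac{|\xi|^2\kappa\dd\xi}{(2\pi)^{n-1}}=\pi N\frac{n(n-1)}{n+2},\qquad
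Z=\frac{3\pi Nn}{n+2}.
\end{equation}

For a density $m$, let $m_y$ be multiplication by $m(y,\cdot)$ on $\cH_0$. Let $T_y(\cdot,\cdot)$ be the integral kernel of $\kappa^{1/2}m_y\kappa$, and set
\begin{equation}\label{eq:rho}
\rho_\zeta(y,x')=Z^{-1}\|T_y(\cdot,x')\|_{L^2}^2.
\end{equation}

\begin{lemma}\label{lem:map}
For every density $m$ and every $\zeta$, there is a map $P$ adapted to $m$ with
\begin{equation*}
|\nabla P|^2=\frac{n}{n+2}\,(n-1+\rho_\zeta)\quad\text{almost everywhere}.
\end{equation*}
\end{lemma}
\begin{proof}
The self-adjoint operators $K(y)=\kappa^{1/2}m_y\kappa^{1/2}$ are uniformly bounded, depend measurably on $y$, and vanish for large $|y|$. For $t\in(-1,1)$, let $U_t(y)$ be the unitary solution of
\begin{equation*}
\partial_yU_t=itK(y)U_t,\qquad U_t(-\infty)=I,
\end{equation*}
and put $S_t=U_t(+\infty)$. Let $\phi_{x'}\in\cH_0$ be the kernel of $\kappa^{1/2}$ centered at $x'$, so that $\langle\phi_{x'},w\rangle=(\kappa^{1/2}w)(x')$. Define $P(x)\in\cH=L^2((-1,1);\cH_0)$ by
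\begin{equation*}
P(x)(t)=(2\pi N)^{-1/2}\,U_t(y)^*\phi_{x'}.
\end{equation*}
This map is Lipschitz. By \eqref{eq:moments}, $|P|=1$ and $|\nabla_{x'}P|^2=n(n-1)/(n+2)$. Since $K(y)\phi_{x'}=T_y(\cdot,x')$, we also have
\begin{equation*}
|\partial_yP|^2=\frac{1}{2\pi N}\cdot\frac23\,Z\rho_\zeta=\frac{n}{n+2}\rho_\zeta.
\end{equation*}

To see that $P$ is adapted, note that $\partial_y(U_t^*U_s)=i(s-t)U_t^*KU_s$. For $v\in\cH$ it follows that
\begin{align*}
N\int|\langle P,v\rangle|^2m\dd x
&=\frac1{2\pi}\iint\int_\R\langle U_t(y)v(t),K(y)U_s(y)v(s)\rangle\dd y\dd s\dd t\\
&=\frac1{2\pi i}\iint\frac{\langle S_tv(t),S_sv(s)\rangle-\langle v(t),v(s)\rangle}{s-t}\dd s\dd t.
\end{align*}
The last integral converges absolutely, so it is the difference of two principal value integrals. The Hilbert transform has norm one on $L^2(\R;\cH_0)$, and each $S_t$ is unitary. Each of the two terms is therefore at most $\frac12\|v\|^2$ in modulus.
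\end{proof}

\subsection{The energy averaged over directions}
Let $\E$ denote the mean over $\zeta\in\mathbb S^{n-1}$. For $q\in\R^n$ with projection $q'$ onto $\zeta^\perp$, write $\kappa_q=\kappa(\cdot+q')$ and
\begin{equation*}
\psi_\zeta(q)=\frac{1}{(2\pi)^{n-1}Z}\int\kappa^2\kappa_q\dd\xi,\qquad\psi=\E\psi_\zeta.
\end{equation*}
The reflection $\xi\mapsto-\xi-q'$ shows that $\int\kappa^2\kappa_q=\int\kappa\kappa_q^2$. For a bounded, compactly supported function $a$, Plancherel's theorem then gives
\begin{equation}\label{eq:HS}
\begin{aligned}
\int_\R\|\kappa^{1/2}a_y\kappa\|_{\HS}^2\dd y&=Z\int\psi_\zeta|\widehat a|^2\dd q,\\
\int_\R\|\kappa^{1/2}[a_y,\kappa]\|_{\HS}^2\dd y&=Z\int(1-\psi_\zeta)|\widehat a|^2\dd q.
\end{aligned}
\end{equation}
The bounds on $\psi$ below are uniform in the dimension, which is essential.

\begin{lemma}\label{lem:symbol}
For all $q\in\R^n$,
\begin{equation*}
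0\le\psi(q)\le\frac{18}{1+|q|^2},\qquad
\frac1{12}\,\frac{|q|^2}{1+|q|^2}\le1-\psi(q)\le\frac{2|q|^2}{1+|q|^2}.
\end{equation*}
\end{lemma}
\begin{proof}
The weighted inequality of arithmetic and geometric means gives
\begin{equation*}
\kappa(\xi-q'/3)^2\,\kappa(\xi+2q'/3)\le\bigl(n-\tfrac29|q'|^2-|\xi|^2\bigr)_+^{3/2}.
\end{equation*}
Integrating and rescaling, we find
\begin{equation*}
\psi_\zeta(q)\le\Bigl(1-\frac{2|q'|^2}{9n}\Bigr)_+^{(n+2)/2}\le e^{-|q'|^2/9}\le\frac{1}{1+s|q|^2/9},
\end{equation*}
where $s=|q'|^2/|q|^2\in[0,1]$. Hence
\begin{equation*}
\psi_\zeta(q)\le\frac{9}{s(1+|q|^2)},\qquad 1-\psi_\zeta(q)\ge\frac s9\,\frac{|q|^2}{1+|q|^2}.
\end{equation*}
Since $\E s^{-1}=\frac{n-2}{n-3}\le2$ and $\E s=\frac{n-1}{n}\ge\frac34$, the upper bounds on $\psi$ follow.

Next, $\kappa^2\kappa_q+\kappa\kappa_q^2\ge2(\kappa\kappa_q)^{3/2}$, so
\begin{equation*}
2(2\pi)^{n-1}Z\,(1-\psi_\zeta(q))\le\int\bigl(\kappa^{3/2}-\kappa_q^{3/2}\bigr)^2\le|q'|^2\int|\partial_1\kappa^{3/2}|^2.
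\end{equation*}
The last integral equals $-\frac94\int\xi_1\partial_1\kappa=\frac94\int\kappa$. By \eqref{eq:moments}, $1-\psi_\zeta(q)\le\frac{3(n+2)}{8n}|q|^2$. Thus $1-\psi\le\min\{1,|q|^2\}$, which gives the remaining bound.
\end{proof}

Let $G=(1-\Delta)^{-1}$. Its convolution kernel, also denoted by $G$, is positive, radially decreasing, and has integral one. Write $\|a\|_*^2=\int a\,Ga$ for the squared $H^{-1}$ norm. For a density $\alpha\le1$ put
\begin{equation}\label{eq:B}
b=1-G\alpha,\qquad
\cB=\cB(\alpha)=\int\alpha b=\int\alpha(1-\alpha)+\int\frac{|q|^2}{1+|q|^2}|\widehat\alpha|^2\dd q.
\end{equation}
Then $0\le b\le1$ and $\int|\nabla b|^2\le\cB$. When $\alpha=\mathbf1_\Om$, the quantity $\cB$ is a nonlocal perimeter of $\Om$.

\begin{lemma}\label{lem:energy}
There is an absolute constant $C_1$ such that, for all densities $m$ and $\alpha\le1$, the function \eqref{eq:rho} satisfies
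\begin{align}
\E\int\rho_\zeta&\le\int\alpha+2\int(1-b)(m-\alpha)-\frac{\cB}{16}+C_1\|m-\alpha\|_*^2,\label{eq:energy1}\\
\E\int\bigl(\sqrt{\rho_\zeta}-\alpha\bigr)^2&\le4\cB+36\|m-\alpha\|_*^2.\label{eq:energy2}
\end{align}
\end{lemma}
\begin{proof}
Put $a=m-\alpha$. By \eqref{eq:HS},
\begin{equation*}
\E\int\rho_\zeta=\int\psi|\widehat m|^2=\int\psi|\widehat\alpha|^2+2\int a\,\psi(D)\alpha+\int\psi|\widehat a|^2.
\end{equation*}
By Lemma~\ref{lem:symbol} and \eqref{eq:B}, the first term on the right is at most $\int\alpha-\cB/12$, and the last is at most $18\|a\|_*^2$. Write $\psi(D)\alpha=1-b+\beta$, where $\beta=(\psi(D)-G)\alpha$. Lemma~\ref{lem:symbol} shows that the symbol of $\psi(D)-G$ is bounded in modulus both by $18/(1+|q|^2)$ and by $2|q|^2/(1+|q|^2)$. Hence $\|\beta\|_{H^1}^2\le36\cB$, and
\begin{equation*}
2\int a\beta\le12\|a\|_*\cB^{1/2}\le\frac{\cB}{48}+C\|a\|_*^2.
\end{equation*}
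This proves \eqref{eq:energy1}.

For \eqref{eq:energy2}, decompose
\begin{equation*}
\kappa^{1/2}m_y\kappa=\kappa^{3/2}\alpha_y+\kappa^{1/2}[\alpha_y,\kappa]+\kappa^{1/2}a_y\kappa.
\end{equation*}
When its second variable is fixed at $x'$, the kernel of $\kappa^{3/2}\alpha_y$ has $L^2$ norm $Z^{1/2}\alpha(y,x')$. The triangle inequality and \eqref{eq:HS} give
\begin{equation*}
\int\bigl(\sqrt{\rho_\zeta}-\alpha\bigr)^2\le2\int(1-\psi_\zeta)|\widehat\alpha|^2+2\int\psi_\zeta|\widehat a|^2.
\end{equation*}
Average over $\zeta$ and apply Lemma~\ref{lem:symbol}.
\end{proof}

\subsection{The map for concentrated mass}
The energy in Lemma~\ref{lem:energy} grows quadratically with the density. The next map has a worse leading constant, but its excess energy is linear in the mass. Fix the continuous function $\Theta$ that equals $0$ on $(-\infty,\frac12]$, equals $\frac\pi2$ on $[1,\infty)$, and is affine in between. Its Lipschitz constant is $\pi$.

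\begin{lemma}\label{lem:coarse}
For every density $\eta$ there are a map $P'$ adapted to $\eta$ and a function $w\ge0$ such that
\begin{equation*}
|\nabla P'|^2\le11n+w,\qquad\int w\le Cn2^{-n}\int\eta.
\end{equation*}
\end{lemma}
\begin{proof}
Let $p_s(x)=(2\pi s)^{-n/2}e^{-|x|^2/2s}$ and $Y_s(x)=p_{s/4}(\cdot-x)^{1/2}\in L^2(\R^n)$. Then $\langle Y_s(x),Y_s(\tilde x)\rangle=e^{-|x-\tilde x|^2/2s}$, so $|Y_s|=1$ and $|\nabla Y_s|^2=n/s$. The bound $\omega_n\le(2\pi e/n)^{n/2}$ gives $N(2\pi s)^{n/2}\le(es)^{n/2}$. Schur's test for the Gram kernel now yields, for every measurable set $A$,
\begin{equation}\label{eq:schur}
N\int_A|\langle Y_s,v\rangle|^2\eta\le(es)^{n/2}\Bigl(\sup_Ap_s*\eta\Bigr)\|v\|^2.
\end{equation}

For $j\ge1$ put $s_j=e^{-1}4^{-j}$, $h_j=p_{s_j}*\eta$, and $\theta_j=\Theta(2^{-jn}h_j)$. Since $\eta$ is bounded, $\theta_j\equiv0$ for large $j$. The recursion
\begin{equation*}
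P_j=(\cos\theta_j)Y_{s_j}\oplus(\sin\theta_j)P_{j+1}
\end{equation*}
therefore terminates, and it defines a Lipschitz map $P'=P_1$ of unit length. For $v=\bigoplus_jv_j$, the Cauchy--Schwarz inequality gives
\begin{equation*}
|\langle P',v\rangle|^2\le\sum_j\mathbf1_{\{h_j<2^{jn}\}}|\langle Y_{s_j},v_j\rangle|^2.
\end{equation*}
As $(es_j)^{n/2}=2^{-jn}$, inequality \eqref{eq:schur} shows that $P'$ is adapted to $\eta$.

Differentiating the recursion, we get $|\nabla P'|^2\le4en+w$ with
\begin{equation*}
w=\sum_{j\ge1}\Bigl(|\nabla\theta_j|^2+\frac{n}{s_{j+1}}\mathbf1_{\{h_j>2^{jn-1}\}}\Bigr).
\end{equation*}
The set $\{h_j>2^{jn-1}\}$ has volume at most $2^{1-jn}\int\eta$. By Cauchy--Schwarz, $|\nabla h_j|^2\le h_j\cdot\bigl((|\nabla p_{s_j}|^2/p_{s_j})*\eta\bigr)$. Since $\int|\nabla p_s|^2/p_s=n/s$, it follows that
\begin{equation*}
\int|\nabla\theta_j|^2\le\pi^22^{-2jn}\int_{\{h_j<2^{jn}\}}|\nabla h_j|^2\le\pi^22^{-jn}\frac{n}{s_j}\int\eta.
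\end{equation*}
Summing over $j$ proves the bound on $\int w$.
\end{proof}

\section{Ingredients for the sharp comparison}\label{sec:comparison}
In this section $B$ is an open ball, and $\alpha\le1$ and $\mu\not\equiv0$ are densities that vanish outside $B$. We denote by $\lambda_j(\alpha,\mu)$ the min-max values, defined as in \eqref{eq:minmax}, of the quotient
\begin{equation*}
\int\alpha|\nabla v|^2\Big/\int|v|^2\mu,\qquad v\in C^\infty(\overline B).
\end{equation*}
Both forms are real and continuous on $H^1(B)$, so complex test functions in $H^1(B)$ give the same values. Put
\begin{equation*}
\mathcal R(\alpha,\mu)=\sum_{j\ge0}\bigl(n-\lambda_j(\alpha,\mu)\bigr)_+.
\end{equation*}

\subsection{Trial maps}
The following is a form of the averaged variational principle of \cite{Kro,EHIS}.

\begin{lemma}\label{lem:trial}
Let $\Psi:\overline B\to\cH$ be Lipschitz, with $\int|\langle\Psi,v\rangle|^2\mu\le\|v\|^2$ for all $v\in\cH$. Then
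\begin{equation*}
\mathcal R(\alpha,\mu)\ge n\int|\Psi|^2\mu-\int\alpha|\nabla\Psi|^2.
\end{equation*}
\end{lemma}
\begin{proof}
By Parseval's identity and monotone convergence, we may assume that $\cH$ is finite-dimensional. Choose an orthonormal basis $v_i$ such that the functions $\Psi_i=\langle\Psi,v_i\rangle$ are orthogonal in $L^2(\mu)$. Their squared norms $t_i$ lie in $[0,1]$. The right-hand side equals $\sum_i\bigl(nt_i-\int\alpha|\nabla\Psi_i|^2\bigr)$. Discard the nonpositive terms and divide each of the $r$ remaining ones by $t_i$. This does not decrease the sum. The result is $rn$ minus the total energy of $r$ functions orthonormal in $L^2(\mu)$. By the min-max principle, it is at most $\sum_{j<r}(n-\lambda_j)\le\mathcal R(\alpha,\mu)$.
\end{proof}

\subsection{Truncation of the density}
We separate a part of $\mu$ with bounded potential.

\begin{lemma}\label{lem:truncate}
For $M>0$ there is a density $\sigma\le\mu$ such that $G\sigma\le M$ on $\R^n$ and $G\sigma=M$ almost everywhere on $\{\sigma<\mu\}$. Moreover,
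\begin{equation}\label{eq:hardy}
\|a\sigma\|_*^2\le M\int a^2\sigma\quad(a\in L^\infty),\qquad
\int v^2\sigma\le M\|v\|_{H^1}^2\quad(v\in H^1(\R^n)).
\end{equation}
\end{lemma}
\begin{proof}
Minimize the convex continuous functional $\frac12\|\sigma\|_*^2-M\int\sigma$ over the weakly compact set $\{0\le\sigma\le\mu\}\subset L^2(B)$. For a minimizer, $h=G\sigma$ satisfies $h\le M$ almost everywhere on $\{\sigma>0\}$ and $h\ge M$ almost everywhere on $\{\sigma<\mu\}$. Testing $-\Delta h+h=\sigma$ with $(h-M)_+$ gives
\begin{equation*}
\int|\nabla(h-M)_+|^2+\int h(h-M)_+=0.
\end{equation*}
Since $h$ is continuous, $h\le M$ everywhere. By Schur's test, $\sigma^{1/2}G\sigma^{1/2}$ has norm at most $M$. Both inequalities in \eqref{eq:hardy} express this fact.
\end{proof}

\subsection{The inequality for bounded densities}
We can now prove the main estimate.

\begin{proposition}\label{prop:main}
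There is an absolute constant $n_0$ such that, for $n\ge n_0$ and every real $\varphi\in C_c^\infty(\R^n)$ with $|\varphi|\le1$,
\begin{equation}\label{eq:main}
\frac{n+2}{nN}\,\mathcal R(\alpha,\mu)\ge n\int\mu-(n-2)\int\alpha+\frac{\cB(\alpha)}{64}+\int\varphi\,(\mu-\alpha)-\|\varphi\|_{H^1}^2.
\end{equation}
\end{proposition}
\begin{proof}
Set $M=n^{2/3}$ and $L=2C_1+2$. Below, $o(1)$ stands for quantities that tend to zero as $n\to\infty$, uniformly in $B$, $\alpha$ and $\mu$. Take $\sigma$ from Lemma~\ref{lem:truncate}, let $b$ and $\cB$ be as in \eqref{eq:B}, and put
\begin{gather*}
\nu=\sigma-\alpha,\qquad u=G\nu,\qquad\cS=\|\nu\|_*^2=\|u\|_{H^1}^2,\\
\cB'=\int\sigma b,\qquad\cT=\int(\mu-\sigma),\qquad\cX=\cS+\cB+\cB'.
\end{gather*}
The functions $u$ and $b$ are Lipschitz. We have $-1\le u\le M$, and $u\ge M-1$ almost everywhere on $\{\sigma<\mu\}$.

\smallskip\noindent\emph{Step 1: the amplitude.} Define
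\begin{equation*}
g=\frac1n\Bigl(Lu-\frac{63}{32}\,b\Bigr),\qquad f=1+g,\qquad m=f\sigma.
\end{equation*}
Then $\|g\|_\infty\le(LM+2)/n=o(1)$. For large $n$ we therefore have $\frac12\le f\le2$, and also $f\ge1$ almost everywhere on $\{\sigma<\mu\}$. Using $b^2\le b$ and \eqref{eq:hardy}, we obtain
\begin{equation}\label{eq:g}
\int\alpha g^2+\int|\nabla g|^2\le\frac{C}{n^2}\cX,\qquad
\|g\sigma\|_*^2\le M\int g^2\sigma\le\frac{CM^2}{n^2}\cX.
\end{equation}
Since $m-\alpha=\nu+g\sigma$, it follows that
\begin{equation}\label{eq:m}
\|m-\alpha\|_*^2\le2\cS+o(1)\cX.
\end{equation}

\smallskip\noindent\emph{Step 2: the trial map.} Let $E=\{u>M/4\}$ and $\theta=\Theta(2u/M)$. Then $\sin\theta=0$ outside $E$, and $\cos\theta=0$ almost everywhere on $\{\sigma<\mu\}$. For $\zeta\in\mathbb S^{n-1}$, let $P$ be the map of Lemma~\ref{lem:map} adapted to $m$. Let $P'$ be the map of Lemma~\ref{lem:coarse} adapted to $\eta=f\mu\mathbf1_E$. Put
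\begin{equation*}
\Psi=(Nf)^{1/2}\bigl((\cos\theta)P\oplus(\sin\theta)P'\bigr).
\end{equation*}
We have $f\mu=m$ almost everywhere on $\{\cos\theta\ne0\}$. By Cauchy--Schwarz,
\begin{equation*}
\int|\langle\Psi,v\oplus v'\rangle|^2\mu\le N\int|\langle P,v\rangle|^2m+N\int|\langle P',v'\rangle|^2\eta\le\|v\|^2+\|v'\|^2.
\end{equation*}
Thus Lemma~\ref{lem:trial} applies. As $P$ and $P'$ have unit length, $|\Psi|^2=Nf$ and
\begin{equation*}
|\nabla\Psi|^2\le N\Bigl(|\nabla\sqrt f|^2+f\bigl(|\nabla P|^2+|\nabla\theta|^2+\mathbf1_E|\nabla P'|^2\bigr)\Bigr).
\end{equation*}
Also $\int f\mu\ge\int m+\cT$. After averaging over $\zeta$, we arrive at
\begin{equation}\label{eq:split}
\frac{n+2}{nN}\,\mathcal R(\alpha,\mu)\ge\Phi+(n+2)\cT-C\int\bigl(|\nabla g|^2+|\nabla\theta|^2+\mathbf1_E|\nabla P'|^2\bigr),
\end{equation}
where
\begin{equation*}
\Phi=(n+2)\int m-(n-1)\int\alpha f-\E\int\alpha f\rho_\zeta.
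\end{equation*}

\smallskip\noindent\emph{Step 3: the error terms.} Chebyshev's inequality and \eqref{eq:hardy} give $|E|\le16\cS/M^2$ and $\int_E\sigma\le16\cS/M$. In particular, $\int\eta\le2\cT+32\cS/M$. Moreover, $\int|\nabla\theta|^2\le4\pi^2\cS/M^2$. By Lemma~\ref{lem:coarse} and \eqref{eq:g}, the last integral in \eqref{eq:split} is at most
\begin{equation}\label{eq:errors}
C\Bigl(\frac{\cX}{n^2}+\frac{n\cS}{M^2}+n2^{-n}(\cT+\cS)\Bigr)=o(1)(\cX+\cT).
\end{equation}

\smallskip\noindent\emph{Step 4: the main term.} Since $\alpha\le1$, we have $\int\alpha f\rho_\zeta\le\int\rho_\zeta+\int g\rho_\zeta$. With $r=\sqrt{\rho_\zeta}-\alpha$,
\begin{equation*}
\rho_\zeta=\alpha-\alpha(1-\alpha)+2\alpha r+r^2.
\end{equation*}
By \eqref{eq:energy2} and \eqref{eq:m}, $\E\int r^2\le C\cX$. Hence \eqref{eq:B} and \eqref{eq:g} yield
\begin{align*}
\E\int g\rho_\zeta&\le\int g\alpha+\|g\|_\infty(\cB+C\cX)+2\Bigl(\int\alpha g^2\Bigr)^{1/2}(C\cX)^{1/2}\\
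&\le\int g\alpha+o(1)\cX.
\end{align*}
In \eqref{eq:energy1} we use \eqref{eq:m} together with
\begin{equation*}
\int b(m-\alpha)=\int b\nu+\int bg\sigma,\qquad\Bigl|\int bg\sigma\Bigr|\le\|g\|_\infty\cB'.
\end{equation*}
Altogether,
\begin{equation*}
\E\int\alpha f\rho_\zeta\le\int\alpha f+2\int(m-\alpha)-2\int b\nu-\frac{\cB}{16}+2C_1\cS+o(1)\cX.
\end{equation*}
Therefore
\begin{equation*}
\Phi\ge n\int f\nu+2\int\alpha+2\int b\nu+\frac{\cB}{16}-2C_1\cS-o(1)\cX.
\end{equation*}
The choice of $g$ gives $n\int f\nu=n\int\nu+L\cS-\frac{63}{32}\int b\nu$. The term $L\cS$ absorbs the quadratic loss $2C_1\cS$. Since $\int b\nu=\cB'-\cB$, we get
\begin{equation}\label{eq:Phi}
\Phi\ge n\int\sigma-(n-2)\int\alpha+2\cS+\frac{\cB+\cB'}{32}-o(1)\cX.
\end{equation}

Insert \eqref{eq:errors} and \eqref{eq:Phi} into \eqref{eq:split}. For $n$ larger than an absolute constant,
\begin{equation*}
\frac{n+2}{nN}\,\mathcal R(\alpha,\mu)\ge n\int\mu-(n-2)\int\alpha+\frac{\cB}{64}+\cS+\cT.
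\end{equation*}
Finally, $\int\varphi(\mu-\alpha)\le\cT+\cS^{1/2}\|\varphi\|_{H^1}\le\cT+\cS+\|\varphi\|_{H^1}^2$, and \eqref{eq:main} follows.
\end{proof}

\section{Proof of main results}\label{sec:proof}
Throughout this section $n\ge n_0$, except in the final paragraph. Constants $c_n,C_n>0$ depend only on $n$ and may change from line to line.

\subsection{Passage to nonatomic measures}
Let $0\ne\mu\in\Mcont(\overline\Om)$. We claim that \eqref{eq:main} remains true with $\alpha=\mathbf1_\Om$, with integration against the measure $\mu$, and with $\lambda_j^N(\Om,\mu)$ in place of $\lambda_j(\alpha,\mu)$.

The set on which the potential $G\mu$ of a finite measure is infinite has zero $H^1$-capacity \cite{AH}. Suppose first that $\mu$ charges this set. Being nonatomic, $\mu$ then charges arbitrarily many disjoint compact sets of zero capacity. Each of them carries a smooth function that is at least one on it and has arbitrarily small energy. These functions can be taken with disjoint supports. Hence all $\lambda_j^N(\Om,\mu)$ vanish, and the claim is trivial.

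We may thus assume that $G\mu<\infty$ holds $\mu$-almost everywhere. By Egorov's theorem there are compact sets $F\subset\overline\Om$, with $\mu(\overline\Om\setminus F)$ arbitrarily small, such that
\begin{equation*}
\sup_{x\in F}\int_{|x-\tilde x|<r}G(x-\tilde x)\dd\mu(\tilde x)\longrightarrow0\qquad(r\downarrow0).
\end{equation*}
Let $\mu_F=\mu|_F\ne0$. By Schur's test, the operator with kernel $G(x-\tilde x)$ on $L^2(\mu_F)$ is a norm limit of Hilbert--Schmidt operators. Restriction of smooth functions therefore extends to a compact operator $I:H^1(\R^n)\to L^2(\mu_F)$. Translations $\tau_a$ are unitary and strongly continuous, so $\|I\tau_a-I\|\to0$ as $a\to0$. Consequently, the mollifications $\mu_\varepsilon$ of $\mu_F$ satisfy
\begin{equation}\label{eq:forms}
\sup_{\|v\|_{H^1}\le1}\Bigl|\int v^2\dd\mu_\varepsilon-\int v^2\dd\mu_F\Bigr|\longrightarrow0\qquad(\varepsilon\downarrow0).
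\end{equation}

Choose an open ball $B\supset\overline\Om$ and put $\alpha_\delta=\mathbf1_\Om+\delta\mathbf1_{B\setminus\Om}$, where $0<\delta<1$. By the Poincar\'e inequality, $\int\alpha_\delta|\nabla v|^2+\int v^2\dd\mu_F$ is equivalent to $\|v\|_{H^1(B)}^2$. Functions in $H^1(B)$ extend boundedly to $\R^n$. Hence \eqref{eq:forms} and the min-max principle give $\lambda_j(\alpha_\delta,\mu_\varepsilon)\to\lambda_j(\alpha_\delta,\mu_F)$ for every $j$. These limits tend to infinity with $j$ because $I$ is compact. Since $\alpha_\delta\ge\mathbf1_\Om$ and $\mu_F\le\mu$, they are at least $\lambda_j^N(\Om,\mu)$. It follows that
\begin{equation*}
\lim_{\varepsilon\downarrow0}\mathcal R(\alpha_\delta,\mu_\varepsilon)\le\sum_{j\ge0}\bigl(n-\lambda_j^N(\Om,\mu)\bigr)_+.
\end{equation*}
Apply Proposition~\ref{prop:main} to $(\alpha_\delta,\mu_\varepsilon)$. Let $\varepsilon\to0$, then $\delta\to0$, and finally $\mu(\overline\Om\setminus F)\to0$. Every term on the right of \eqref{eq:main} converges, and the claim follows.

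\subsection{The sharp weighted Neumann bounds}
Normalize $|\Om|=\mu(\overline\Om)=1$, so that $\ell_j=\lambda_j^N(\Om,\mu)$. Given $z>0$, let $R=(z/n)^{1/2}$. Dilate $\Om$, $\mu$ and $\varphi$ by $R$, and give the dilated measure the total mass $R^n$. Its eigenvalues are $n\ell_j/z$, and $NR^n=(z/W_n)^{n/2}$. Inequality \eqref{eq:main} becomes
\begin{equation}\label{eq:scaled}
\sum_{j\ge0}(z-\ell_j)_+\ge\frac{2}{n+2}W_n^{-n/2}z^{1+n/2}\Bigl(1+\frac{\cB(\mathbf1_{R\Om})}{128R^n}+\frac{D_z(\varphi)}{2}\Bigr),
\end{equation}
where
\begin{equation*}
D_z(\varphi)=\int\varphi\dd\mu-\int_\Om\varphi\dd x-\|\varphi\|_{L^2}^2-\frac nz\|\nabla\varphi\|_{L^2}^2.
\end{equation*}
Let $B^*$ be a ball of volume $R^n$. The Riesz rearrangement inequality \cite[Theorem~3.7]{LL} gives
\begin{equation*}
\cB(\mathbf1_{R\Om})\ge\cB(\mathbf1_{B^*})=\int G(x)\,|B^*\setminus(B^*+x)|\dd x\ge c_nR^n\min\{1,R^{-1}\}.
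\end{equation*}
Taking $\varphi=0$ in \eqref{eq:scaled} proves \eqref{eq:riesz}, and with it \eqref{eq:individual}.

For $z=\ell_{k-1}$ we have $\sum_{j<k}\ell_j=kz-\sum_j(z-\ell_j)_+$. Suppose that $z>0$ and that the last factor in \eqref{eq:scaled} is at least $1+\epsilon$ for this $z$. Then
\begin{equation}\label{eq:legendre}
\begin{aligned}
\sum_{j=0}^{k-1}\ell_j&\le\max_{t\ge0}\Bigl(kt-\frac{2(1+\epsilon)}{n+2}W_n^{-n/2}t^{1+n/2}\Bigr)\\
&=(1+\epsilon)^{-2/n}\frac{n}{n+2}W_nk^{1+2/n}.
\end{aligned}
\end{equation}
By \eqref{eq:individual}, $z\le C_nk^{2/n}$, so we may take $\epsilon=c_nk^{-1/n}$. This proves \eqref{eq:sum}. If $z=0$, the sum vanishes and \eqref{eq:sum} is immediate.

\subsection{Sharpness and rigidity in Theorem~\ref{thm:main}}
On a Lipschitz domain, \eqref{eq:weyl} shows that $\mu=dx$ attains the leading terms of \eqref{eq:riesz} and \eqref{eq:sum} asymptotically. On the unit cube $Q$, counting lattice points gives $\ell_j(Q,dx)\ge W_nj^{2/n}-C_nj^{1/n}$. Hence
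\begin{equation}\label{eq:cube}
\sum_{j=0}^{k-1}\ell_j(Q,dx)\ge\frac{n}{n+2}W_nk^{1+2/n}-C_nk^{1+1/n},
\end{equation}
and the remainder in \eqref{eq:sum} has optimal order.

Now let $|\Om|=1$ and assume \eqref{eq:extremal}. Then $z_k=\ell_{k-1}(\Om,\mu_k)\to\infty$. Suppose that $\mu_k$ does not converge weakly to $\mathbf1_\Om\dd x$. Along a subsequence there are $\varphi\in C_c^\infty(\R^n)$ with $|\varphi|\le1$ and $\delta>0$ such that
\begin{equation*}
\int\varphi\dd\mu_k-\int_\Om\varphi\dd x\ge\delta.
\end{equation*}
Fix $t\in(0,1)$ with $t\|\varphi\|_{L^2}^2\le\delta/4$. For large $k$ in the subsequence, the measure $\mu_k$ satisfies $D_{z_k}(t\varphi)\ge t\delta/2$. Thus \eqref{eq:legendre} holds with the fixed number $\epsilon=t\delta/4$, which contradicts \eqref{eq:extremal}. This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:steklov}}
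The boundary measure of a bounded Lipschitz domain is finite and nonatomic. Therefore \eqref{eq:steklov-sum} follows from \eqref{eq:sum} and \eqref{eq:steklov}.

For the other assertions we use \cite[Theorem~1.11]{GKL}. For a bounded Lipschitz domain $\Om\subset\R^n$, $n\ge2$, and a bounded density $0\le\beta\not\equiv0$ on $\Om$, it provides Lipschitz domains $\Om^\varepsilon\subset\Om$ such that
\begin{equation*}
\sigma_j(\Om^\varepsilon)|\partial\Om^\varepsilon|\,|\Om^\varepsilon|^{(2-n)/n}\longrightarrow\ell_j(\Om,\beta\dd x)\qquad\text{for every }j.
\end{equation*}
With $\Om=Q$ and $\beta=1$, inequality \eqref{eq:cube} gives the lower bound on the supremum. With the annulus and the density of Remark~\ref{rem:plane}, we obtain planar domains that violate \eqref{eq:steklov-sum} even for $c_n=0$.\qed

\end{document}
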